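\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\N}{\mathcal N}
\newcommand{\V}{\mathcal V}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{On Infinite-Dimensional Oscillation in Ergodic Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the maximal, square function, oscillation, jump and variational inequalities for averages over an arbitrary nested sequence of centered rectangles in $\Z^d$, on $L^p$ for all $1<p<\infty$, with constants that depend neither on the sequence nor on $d$. Consequently, for countably many commuting measure preserving transformations, the pointwise ergodic theorem holds in $L^p$, $p>1$, along every increasing sequence of centered rectangles. It can fail in $L^1$.
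\end{abstract}

\maketitle

\section{Introduction}
Let $T_1,T_2,\dots$ be commuting invertible measure preserving transformations of a probability space $(X,\Sigma,\mu)$. They define an action $T^m=\prod_iT_i^{m_i}$ of $\Z^\infty=\bigcup_d\Z^d$, the group of finitely supported integer sequences. Finite sets $E_t\subset\Z^\infty$ give the averages
\[ M_tf:=\frac1{|E_t|}\sum_{m\in E_t}f\circ T^m .\]
When only $d$ of the transformations are used, the theorems of Birkhoff and Wiener give almost everywhere convergence along intervals and cubes. Tempelman's theorem \cite{T} gives it along every nested F\o lner sequence with $|E_t-E_t|\le C|E_t|$. This covers nested rectangles, for which one can take $C=2^d$. By Calder\'on's transference principle \cite{C}, the inequalities behind these theorems reduce to inequalities for the operators
\[ A_tf(x):=\frac1{|E_t|}\sum_{m\in E_t}f(x-m),\qquad x\in\Z^d.\]

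Since the work of Bourgain \cite{B1}, the convergence of a sequence $(F_t)$ has been measured in three ways. The \emph{jump count} $J_\lambda(F_t)$ is the largest number of pairs $s_1<t_1\le s_2<t_2\le\dots$ with $|F_{t_l}-F_{s_l}|>\lambda$ for each $l$. The \emph{oscillation} along a fixed increasing sequence $\tau=(\tau_l)$, and the \emph{$r$-variation}, are
\[ \OO_\tau(F_t):=\Big(\sum_l\max_{\tau_l\le s,t\le\tau_{l+1}}|F_t-F_s|^2\Big)^{1/2},\quad
\V^r(F_t):=\sup_{t_0<t_1<\dots}\Big(\sum_l|F_{t_{l+1}}-F_{t_l}|^r\Big)^{1/r}.\]
Jones, Kaufman, Rosenblatt and Wierdl \cite{JKRW} developed the one-dimensional theory. Jones, Rosenblatt and Wierdl then proved $L^p$ inequalities for nested rectangles in $\Z^d$ \cite{JRW1}, and weak-type inequalities for families resembling cubes \cite{JRW2}. Krause \cite{K} added high-$L^p$ and weighted estimates, and a weak-type bound for the square function of nested rectangles with dyadic sides.

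The constants obtained in these papers grow with $d$, so the results give nothing for $\Z^\infty$. The covering methods meet a real obstacle there. Hochman \cite{H} showed that $\Z^\infty$ has no F\o lner sequence satisfying Tempelman's condition, and that the tempered sequences required by Lindenstrauss's theorem \cite{L} must grow super-exponentially. Even the natural sequence $[-t,t]^t$ is not tempered.

For the dilates of a \emph{single} body, on the other hand, there is a dimension-free theory. It began with Stein \cite{S3} and Bourgain \cite{B2}. Bourgain \cite{B3} proved the dimension-free maximal inequality for cubes in $\R^d$ for all $p>1$, and Mirek, Niksi\'nski, Szarek and Wr\'obel \cite{MNSW} have just extended it to unconditional convex bodies. For the cubes $[-t,t]^d\cap\Z^d$, the maximal inequality is due to Bourgain, Mirek, Stein and Wr\'obel \cite{BMSW} for $p>3/2$, and to Mirek, Szarek and Wr\'obel \cite{MSW2} for $p>1$. Variational and jump inequalities for these cubes were proved for $3/2<p<4$ in \cite{BMSW,MSZ2}. Together, the two theories suggest the following question.

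\begin{quote}
Is the oscillation theory of nested rectangles dimension-free, when each side is allowed to grow at its own pace?
\end{quote}

We show that it is, provided the rectangles are centered.

\begin{definition}
A \emph{chain} in $\Z^d$ is a sequence of sets
\[ E_t=\prod_i\{-n_i(t),\dots,n_i(t)\},\qquad t=0,1,2,\dots,\]
where each $n_i$ is a non-decreasing sequence of non-negative integers. Chains in $\Z^\infty$ are defined in the same way, with only finitely many $n_i(t)$ non-zero for each $t$.
\end{definition}

\begin{theorem}\label{main}
For each $1<p<\infty$ there is a constant $C_p$ such that for every $d$, every chain in $\Z^d$, every $\lambda>0$ and every increasing sequence $\tau$,
\[ \big\|\lambda J_\lambda(A_tf)^{1/2}\big\|_{L^p(\Z^d)}+\big\|\OO_\tau(A_tf)\big\|_{L^p(\Z^d)}\le C_p\|f\|_{L^p(\Z^d)}.\]
\end{theorem}

\begin{cor}\label{cor}
For $1<p<\infty$ and $r>2$, uniformly in $d$ and in the chain,
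\[ \Big\|\sup_t|A_tf|\Big\|_p+\Big\|\Big(\sum_t|(A_{t+1}-A_t)f|^2\Big)^{1/2}\Big\|_p+\|\V^r(A_tf)\|_p\le C_{p,r}\|f\|_p.\]
These inequalities, and those of Theorem \ref{main}, also hold for the Lebesgue averages over any nested sequence of centered axis-parallel rectangles in $\R^d$.
\end{cor}

The case of equal sides contains the results on cubes quoted above. Since the constants do not depend on $d$, we may also use all the transformations at once.

\begin{theorem}\label{erg}
Let $(E_t)$ be any chain in $\Z^\infty$, and let $f\in L^p(X)$, $1<p<\infty$. Then the inequalities of Theorem \ref{main} and Corollary \ref{cor} hold for $M_tf$, and $M_tf$ converges almost everywhere. If $n_i(t)\to\infty$ for each $i$, the limit is the conditional expectation of $f$ on the invariant $\sigma$-algebra.
\end{theorem}

No growth condition is imposed. The theorem applies to $[-t,t]^t$, and to F\o lner chains with $|E_{t+1}|\le3|E_t|$. By prime factorization it applies to actions of the multiplicative group of positive rationals, along the sets $\{m/t!:m\mid(t!)^2\}$.

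The hypotheses cannot be relaxed in the most obvious directions.

\begin{proposition}\label{sharp}
\begin{enumerate}
\item For the one-sided cubes $\{0,\dots,t-1\}^d$, the $L^2$ norm of the square function is at least $cd^{1/4}$ for large $d$.
\item There is a nested sequence of convex lattice polygons in $\Z^2$, symmetric in both axes, whose square function is unbounded on $L^2$.
\item There are an ergodic $\Z^\infty$-action, a chain exhausting $\Z^\infty$, and an $f\in L^1$ such that $M_tf$ diverges almost everywhere.
\end{enumerate}
\end{proposition}

We do not address the weak-type $(1,1)$ problem for nested rectangles in a fixed dimension, which is posed in \cite{JRW2} and studied in \cite{K}.

The dimension-free arguments for dilates rest on a Littlewood--Paley decomposition in the single quantity $t|\xi|$. A chain has $d$ unrelated scales, and at a given frequency its symbols can stay away from both $0$ and $1$ for arbitrarily long. We therefore work with martingales that follow the chain one step at a time. The proof has two parts. First, a smoothed version of $A_tf$ is written as a sum of averages of martingales, at a cost that is logarithmic in the smoothing parameter. Second, the smoothing error is written as an average of processes that are not martingales, since they depend on future signs. We show that these processes nevertheless fluctuate like martingales, and this yields a power gain on $L^2$.

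Several ingredients are borrowed. The heat smoothing comes from \cite{B3}. The martingale dilation is a form of Rota's theorem \cite{R}, used as in Stein's multiplier theorem \cite{S2}, with operator coefficients in the spirit of \cite{KW}. Perturbing each factor of a product measure by a convex combination, and then interpolating, is an idea that appears in \cite{MSW2,MNSW}. The bootstrap in $p$ is that of \cite{NSW,DR}, and the time change in \S4 is modeled on the classical proof of L\'epingle's inequality. A related result is the $L^2$ jump inequality of \cite{LMWW} for monotone sequences of positive semidefinite, positivity preserving operators. It does not apply to the $A_t$, whose symbols change sign and are not monotone in $t$.

\bigskip

The paper is organized as follows.

In \S2 we collect our tools and reduce Theorem \ref{main} to two propositions.

In \S3 we prove the $L^p$ estimate for the smoothed averages.

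In \S4 we prove the $L^2$ estimate for the smoothing error.

In \S5 we deduce Corollary \ref{cor} and Theorem \ref{erg}.

The appendix, \S6, contains the proof of Proposition \ref{sharp}.

\subsection{Notation}
We write $X\lesssim Y$ if $X\le CY$, and $X\approx Y$ if $X\lesssim Y\lesssim X$. Implied constants may depend on Lebesgue exponents and interpolation parameters. They never depend on $d$, on the chain, or on the smoothing parameter $u$ introduced below. The letters $c,C$ denote positive absolute constants, and $y\wedge1:=\min(y,1)$. We use the same letter for a convolution operator on $\Z^d$ and for its symbol on $[-\frac12,\frac12]^d$.

\section{Preliminaries}

\subsection{The fluctuation functional}
For a finite sequence of functions on a $\sigma$-finite measure space, set
\[ \N_p(F_t):=\sup_{\lambda>0}\big\|\lambda J_\lambda(F_t)^{1/2}\big\|_p+\sup_\tau\|\OO_\tau(F_t)\|_p.\]
This functional is homogeneous, and it does not increase on passing to a subsequence. It is unchanged if we reverse time, repeat terms, or add a fixed function to every term.

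\begin{lemma}\label{N}
Let $1<p,p_0,p_1<\infty$.
\begin{enumerate}
\item If $\E_t$ are the conditional expectations of an increasing or decreasing filtration, then $\N_p(\E_tF)\lesssim\|F\|_p$.
\item If the $F_t$ are functions on $X\times\Omega$, integrable over the probability space $\Omega$, then $\N_p(\int_\Omega F_t)\lesssim\N_p(F_t)$. Consequently $\N_p$ satisfies Minkowski's inequality for sums and integrals, up to a constant depending only on $p$.
\item Suppose linear operators $U_t$ satisfy $\N_{p_k}(U_tf)\le K_k\|f\|_{p_k}$ for $k=0,1$. If $1/p=(1-\vartheta)/p_0+\vartheta/p_1$ with $0<\vartheta<1$, then $\N_p(U_tf)\lesssim K_0^{1-\vartheta}K_1^\vartheta\|f\|_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) consists of the martingale jump inequality \cite{PX,B1,MSZ1} and the martingale oscillation inequality \cite{JKRW,MSW1}. The other parts are essentially contained in \cite{MSZ1}, and we give short proofs. For the seminorm $\OO_\tau$ they follow from Jensen's inequality and the Marcinkiewicz theorem, so we consider only the jumps.

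For (2), fix $b\in[1,2)$ with $bp\ge2$, and let
\[ \Psi_\lambda(F_t):=\max_{s_1<t_1\le s_2<\dots}\Big(\sum_l(|F_{t_l}-F_{s_l}|-\lambda)_+^b\Big)^{1/b}.\]
Then $\Psi_\lambda^{bp/2}$ is a convex function of the sequence, and
\[ \lambda^bJ_{2\lambda}\le\Psi_\lambda^b\le\sum_{k\ge0}(2^{k+1}\lambda)^bJ_{2^k\lambda}.\]
By Jensen's inequality,
\[ \Big\|\lambda J_{2\lambda}\Big(\int_\Omega F_t\Big)^{1/2}\Big\|_p\le\lambda^{1-b/2}\big\|\Psi_\lambda(F_t)^{b/2}\big\|_p\le\sum_{k\ge0}2^{(k+1)b/2-k}\N_p(F_t)\lesssim\N_p(F_t).\]
For Minkowski's inequality, suppose $\N_p(F_t^\omega)\le g(\omega)$ with $g$ positive and integrable. Apply the bound just proved to $F_t^\omega/g(\omega)$, with the probability measure proportional to $g\,d\omega$.

For (3), the usual proof of the Marcinkiewicz theorem splits $f$ only once at each height. It applies without change, because $J_\lambda(F_t+F_t')\le J_{\lambda/2}(F_t)+J_{\lambda/2}(F'_t)$ and the hypotheses are uniform in $\lambda$.
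\end{proof}

\subsection{A martingale dilation}\label{dil}
For a finite sequence of convolution operators, let $R_p(B_t)$ be the best constant in
\[ \Big\|\Big(\sum_t|B_tg_t|^2\Big)^{1/2}\Big\|_p\le R_p(B_t)\Big\|\Big(\sum_t|g_t|^2\Big)^{1/2}\Big\|_p.\]
This is a submultiplicative norm, and it is monotone under domination of non-negative kernels.

Call a symbol $h$ \emph{lazy} if it is the Fourier transform of a symmetric probability measure $\nu$ on $\Z^d$ with $\nu(\{0\})\ge\frac12$. In that case $h(\xi)=\EE\cos^2(\pi v\cdot\xi)$, where $v$ has law $2\nu-\delta_0$.

Let $h_1,\dots,h_N$ be lazy, and put $H_t:=h_1\cdots h_t$, with $H_0=1$. Take corresponding random vectors $v_1,\dots,v_N$ and fair bits $\beta_1,\dots,\beta_N\in\{0,1\}$, all independent. Let $\Omega$ be the countable probability space of pairs $(v,\beta)$, let $\Pi$ denote integration over $\Omega$, and put $\sigma_t:=(-1)^{\beta_t}$. On $\Z^d\times\Omega$, let $\F_t$ be the $\sigma$-algebra generated by
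\[ v_1,\dots,v_N,\qquad x+\beta_1v_1+\dots+\beta_tv_t,\qquad\beta_{t+1},\dots,\beta_N.\]
This is a decreasing filtration. On each atom of $\F_N$ the $\sigma_t$ are independent fair signs, and $\F_t$ is generated there by $\sigma_{t+1},\dots,\sigma_N$. The conditional expectations are
\[ \E_tF(x,v,\beta)=2^{-t}\sum_{\beta'\in\{0,1\}^t}F\Big(x+\sum_{s\le t}(\beta_s-\beta_s')v_s,\ v,\ (\beta',\beta_{t+1},\dots,\beta_N)\Big).\]
Convolution operators in $x$ commute with $\E_t$, with $\Pi$, and with multiplication by $\sigma_j$.

For fixed $v$, the mean of $e^{2\pi i(\beta-\beta')v\cdot\xi}$ over two fair bits is $\cos^2(\pi v\cdot\xi)$. With the additional factor $(-1)^{\beta+\beta'}$, the mean is $\sin^2(\pi v\cdot\xi)$. Hence, for a function $f$ of $x$ alone and $1\le j\le t$,
\begin{equation}\label{proj}
\Pi\E_tf=H_tf,\qquad\Pi\big(\sigma_j\E_t(\sigma_jf)\big)=H_t^jf,\qquad H_t^j:=(1-h_j)\prod_{s\le t,\ s\ne j}h_s.
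\end{equation}

\begin{lemma}\label{rota}
Let $1<p<\infty$. Then $R_p(H_t)\lesssim1$. Moreover, if the $B_s$ are convolution operators with summable kernels, then
\[ \N_p\Big(\sum_{s\le t}B_s(H_{s-1}-H_s)f\Big)\lesssim R_p(B_s)\|f\|_p.\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{proj} and Stein's inequality \cite{S2}, which states that $(g_t)\mapsto(\E_tg_t)$ is bounded on $L^p(\ell^2)$.

For the second, put $d_s:=(\E_{s-1}-\E_s)f$ and $F:=\sum_sB_sd_s$. The martingale differences of $F$ are the $B_sd_s$. We use Burkholder's square function inequality twice, and the definition of $R_p$ at each point of $\Omega$, to get $\|F\|_p\lesssim R_p(B_s)\|f\|_p$. The sequence to be estimated is $\Pi(F-\E_tF)$, so parts (1) and (2) of Lemma \ref{N} finish the proof.
\end{proof}

\subsection{Symbols}
Fix $0<u\le1$ and put $L:=\log(e/u)$. For $|\theta|\le\frac12$ and $y\ge0$, let
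\[ a_n(\theta):=\frac{\sin((2n+1)\pi\theta)}{(2n+1)\sin\pi\theta},\qquad w_n(\theta):=e^{-un^2\sin^2\pi\theta},\qquad\phi(y):=(y\wedge1)+uy.\]
Thus $a_n$ is the symbol of the average over $\{-n,\dots,n\}$. For $n\ge1$,
\begin{equation}\label{incr}
a_n-a_{n-1}=\gamma_n^0-\gamma_n^1,\qquad\gamma_n^0:=\frac{2(1-a_{n-1})}{2n+1},\quad\gamma_n^1:=\frac{2(1-\cos2\pi n\theta)}{2n+1}.
\end{equation}
Let $\kappa_n:=1$ if $n\in\{1,2,4,8,\dots\}$, and $\kappa_n:=1/n$ otherwise.

\begin{lemma}
For $n\ge1$ and $y:=n^2\theta^2$,
\begin{gather}
1-|a_n|\approx1-a_n\approx y\wedge1,\qquad|a_n|\lesssim(1+y)^{-1/2},\qquad w_n\le e^{-4uy},\label{s1}\\
0\le\gamma_n^0,\gamma_n^1\lesssim\frac{y\wedge1}n,\qquad|a_nw_n-a_{n-1}w_{n-1}|\lesssim\frac{y\wedge1}ne^{-uy/2},\label{s2}\\
\sum_{m=1}^n\kappa_m(m^2\theta^2\wedge1)\lesssim L\phi(y).\label{s3}
\end{gather}
\end{lemma}

\begin{proof}
We use $2|\theta|\le|\sin\pi\theta|\le\pi|\theta|$. If $(2n+1)|\theta|\ge1$, then $|a_n|\le(2(2n+1)|\theta|)^{-1}\le\frac12$. Otherwise $a_n\ge0$, and $1-a_n=\frac2{2n+1}\sum_{|m|\le n}\sin^2\pi m\theta\approx y$. This gives \eqref{s1} and the first part of \eqref{s2}.

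For the second part of \eqref{s2}, note that $w_{n-1}\lesssim e^{-uy}$, also when $n=1$. Hence $0\le w_{n-1}-w_n\lesssim n^{-1}uye^{-uy}$, and $uye^{-uy/2}\lesssim y\wedge1$.

The sum in \eqref{s3} is $\lesssim\log(1+y)$. This is at most $y$ when $y\le1$, and at most $\log(1/u)+uy$ when $y>1$.
\end{proof}

\subsection{Reductions}
By monotone convergence it suffices to treat finite chains. After deleting repetitions and inserting further rectangles, we may assume that the chain $E_0,\dots,E_N$ is \emph{saturated}. This means that $E_0=\{0\}$, and that at each time $t\ge1$ exactly one coordinate $i(t)$ changes, with $n_{i(t)}$ increasing by one to a value we call $n(t)$. Define
\[ Q_t:=\sum_in_i(t)^2\sin^2\pi\xi_i,\qquad W_t=W_t^u:=e^{-uQ_t},\qquad\Lambda_t:=\sum_i\phi(n_i(t)^2\xi_i^2).\]
Then $A_tW_t=\prod_i(a_{n_i(t)}w_{n_i(t)})(\xi_i)$, and $\Lambda_t$ is non-decreasing in $t$. As $s$ runs from $1$ to $t$, the pair $(i(s),n(s))$ runs once through all $(i,n)$ with $1\le n\le n_i(t)$. So \eqref{s3} gives
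\begin{equation}\label{budget}
\sum_{s\le t}\kappa_{n(s)}\big(n(s)^2\xi_{i(s)}^2\wedge1\big)\lesssim L\Lambda_t.
\end{equation}

Let $\mathbf R_p$ be the supremum of $R_p(A_t)$ over all finite chains, saturated or not, in all dimensions. We have $\mathbf R_2=1$, and $\mathbf R_p=\mathbf R_{p'}$ by duality. Theorem \ref{main} rests on the following two estimates for saturated chains.

\begin{proposition}\label{smooth}
Suppose $1<p_0<\infty$ and $\mathbf R_{p_0}<\infty$. Let $1/p=(1-\vartheta)/p_0+\vartheta/2$ with $0<\vartheta<1$. Then
\[ \N_p(A_tW_t^uf)\lesssim\mathbf R_{p_0}L^2\|f\|_p.\]
\end{proposition}

\begin{proposition}\label{rough}
We have $\N_2(uQ_tA_tW_t^uf)\lesssim u^{1/4}L^{3/2}\|f\|_2$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}, assuming the propositions]
Write
\[ A_t=A_tW_t^1+\sum_{k\ge1}D_t^k,\qquad D_t^k:=A_tW_t^{2^{-k}}-A_tW_t^{2^{1-k}}=\int_{2^{-k}}^{2^{1-k}}uQ_tA_tW_t^u\,\frac{du}u.\]
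For a fixed finite chain the series converges in operator norm. By Proposition \ref{rough} and Lemma \ref{N}(2),
\[ \N_2(D_t^kf)\lesssim k^{3/2}2^{-k/4}\|f\|_2.\]
Proposition \ref{smooth} with $p_0=2$ and $u=1$ handles the first term. This proves the theorem for $p=2$.

Next suppose that $\mathbf R_{p_0}<\infty$ and that $p$ lies strictly between $2$ and $p_0$. Choose $p_1$ strictly between $p$ and $p_0$. Proposition \ref{smooth} gives $\N_{p_1}(D_t^kf)\lesssim\mathbf R_{p_0}k^2\|f\|_{p_1}$. By Lemma \ref{N}(3), the bounds for $\N_p(D_t^kf)$ decay exponentially in $k$. Summing them proves the theorem for this $p$.

Conversely, suppose the theorem holds for an exponent $q$. Taking a single block in $\OO_\tau$ gives $\|\sup_t|A_tg|\|_q\lesssim\|g\|_q$. For $g\ge0$ we have
\[ \sum_x\sum_t|A_tg_t|^2g\le\sum_x\Big(\sum_t|g_t|^2\Big)\sup_tA_tg,\]
so $\mathbf R_{2q'}<\infty$. By duality, $\mathbf R_{p_0}<\infty$ for both solutions of $|1/p_0-1/2|=1/(2q)$. The theorem therefore holds whenever $|1/p-1/2|<1/(2q)$.

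Starting from $q=2$ and iterating, we obtain the ranges $|1/p-1/2|<\frac14,\frac38,\frac7{16},\dots$. These exhaust $1<p<\infty$.
\end{proof}

\section{$L^p(\Z^d)$ Estimates for the Smoothed Averages}
Here we prove Proposition \ref{smooth}. By \eqref{incr}, each increment of the chain contains a difference of two generators of random walks. We run each walk slowly, and divide its symbol out of the remaining factors. The quotient need not be a positive operator, so we estimate it by interpolation from nearby positive ones.

\begin{proof}[Proof of Proposition \ref{smooth}]
Put $A_t':=\prod_{i\ne i(t)}a_{n_i(t)}(\xi_i)$. Then
\[ A_tW_t-A_{t-1}W_{t-1}=A_{t-1}(W_t-W_{t-1})+\big(\gamma_{n(t)}^0-\gamma_{n(t)}^1\big)(\xi_{i(t)})\,A_t'W_t.\]

The symbol $e^{-b\sin^2\pi\theta}=e^{-b/2}e^{(b/2)\cos2\pi\theta}$ is lazy for $0\le b\le1$. So $(W_t)$ is a subsequence of the partial products of a sequence of lazy symbols. Apply Lemma \ref{rota}, using the coefficient $A_{t-1}$ for all the steps between $W_{t-1}$ and $W_t$. The partial sums of the first term then have $\N_p\lesssim\mathbf R_p\|f\|_p$, and $\mathbf R_p\le\mathbf R_{p_0}$ by interpolation.

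Now let $\ell_t$ denote either of the two sequences $\gamma^0_{n(t)}(\xi_{i(t)})$, $\gamma^1_{n(t)}(\xi_{i(t)})$. It remains to show that
\begin{equation}\label{goal}
\N_p\Big(\sum_{s\le t}\ell_sA_s'W_sf\Big)\lesssim\mathbf R_{p_0}L^2\|f\|_p.
\end{equation}
With a small absolute constant $c_0\le\frac12$ to be chosen, set
\[ \rho:=\frac{c_0}L,\qquad\eps:=\frac{\rho\vartheta^2}4,\qquad h_t:=(1+\eps\ell_t)^{-1},\qquad H_t:=h_1\cdots h_t.\]
We have $\ell_t=b(1-\widehat\nu)$, where $0<b\le1$ and $\nu$ is a symmetric probability measure. For $\alpha\ge0$, the binomial expansion of
\[ h_t^\alpha=(1+\eps b)^{-\alpha}\Big(1-\frac{\eps b}{1+\eps b}\widehat\nu\Big)^{-\alpha}\]
has non-negative coefficients, and its constant term is at least $e^{-\eps\alpha}$. Hence $h_t^\alpha$ is lazy for $0\le\alpha\le1/(2\eps)$. In particular $h_t$ is lazy.

For complex $z$, define the smooth symbols
\[ B_t(z):=W_t\,H_t^{z/\eps-1}\prod_{i\ne i(t)}\big((1-z)a_{n_i(t)}(\xi_i)+z\big).\]
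Since $H_{t-1}-H_t=\eps\ell_tH_t$, we have
\[ \ell_tA_t'W_t=\eps^{-1}B_t(0)(H_{t-1}-H_t).\]
As $\eps^{-1}\approx L$, Lemma \ref{rota} reduces \eqref{goal} to the estimate
\begin{equation}\label{B0}
R_p(B_t(0))\lesssim\eps^{-1}\mathbf R_{p_0}.
\end{equation}

\emph{The disc $|z|\le\rho$.} If $c_0$ is small, \eqref{s1} gives
\[ |(1-z)a_n+z|\le|a_n|+\rho(1-a_n)\le1-c(n^2\theta^2\wedge1),\]
with $c$ independent of $c_0$. So $W_t$ times the product over $i\ne i(t)$ is $O(e^{-c\Lambda_t})$; the omitted coordinate costs only a bounded factor. By \eqref{s2} and \eqref{budget},
\[ |H_t^{z/\eps-1}|\le H_t^{-2\rho/\eps}\le\exp\Big(2\rho\sum_{s\le t}\ell_s\Big)\le e^{Cc_0\Lambda_t}.\]
Choose $c_0$ so that $Cc_0\le c$. Plancherel's theorem then gives $R_2(B_t(z))\lesssim1$.

\emph{The segment $\eps\le z\le\rho$.} Here $0\le z/\eps-1\le1/(2\eps)$. By Lemma \ref{rota}, both $R_{p_0}(W_t)$ and $R_{p_0}(H_t^{z/\eps-1})$ are $O(1)$. The remaining factor of $B_t(z)$ has a non-negative kernel, which is at most $z^{-1}$ times the kernel of
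\[ \prod_{i=1}^d\big((1-z)a_{n_i(t)}(\xi_i)+z\big)=\sum_{S\subset\{1,\dots,d\}}(1-z)^{|S|}z^{d-|S|}\prod_{i\in S}a_{n_i(t)}(\xi_i).\]
For each $S$, the last product is the sequence of averages over a chain. The weights sum to one and do not depend on $t$. Therefore $R_{p_0}(B_t(z))\lesssim\eps^{-1}\mathbf R_{p_0}$.

\emph{Interpolation.} On the strip $0\le\operatorname{Re}\zeta\le1$, consider
\[ z(\zeta):=\rho\,\frac{\vartheta^2-\zeta^2}{4-\zeta^2}.\]
There $|\vartheta\pm\zeta|\le|2\pm\zeta|$, so $|z(\zeta)|\le\rho$. For real $y$,
\[ z(iy)=\rho\,\frac{\vartheta^2+y^2}{4+y^2}\in[\eps,\rho].\]
Thus the analytic family $(g_t)\mapsto(B_t(z(\zeta))g_t)$ is uniformly bounded on $L^2(\ell^2)$ throughout the strip. On the line $\operatorname{Re}\zeta=0$, its norm on $L^{p_0}(\ell^2)$ is $O(\eps^{-1}\mathbf R_{p_0})$. Since $z(\vartheta)=0$, Stein's interpolation theorem gives \eqref{B0}.
\end{proof}

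\section{$L^2(\Z^d)$ Estimates for the Smoothing Error}

\subsection{Martingales multiplied by future signs}
The method of \S3 must lose as $u\to0$, because the total variation of $n\mapsto a_n(\theta)$ is in general infinite. The following lemma supplies the missing gain. It lets us cut a rough function of time into many pieces and add their contributions in $\ell^2$.

\begin{lemma}\label{future}
Let $\sigma_1,\dots,\sigma_N$ be independent fair signs, and let $\G_t$ be generated by $\sigma_1,\dots,\sigma_t$. For each $\alpha$ in a finite set, suppose we are given a $\G_N$-measurable function $F_\alpha$, an index $j(\alpha)\le N$, and an interval of integers $S_\alpha\subset[0,j(\alpha))$. Assume that the intervals with a common value of $j(\alpha)$ are disjoint. Then
\[ X_t:=\sum_\alpha1_{S_\alpha}(t)\,\sigma_{j(\alpha)}\,\EE(F_\alpha|\G_t)\qquad\text{satisfies}\qquad\N_2(X_t)^2\lesssim\sum_\alpha\|F_\alpha\|_2^2.\]
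\end{lemma}

We first deduce Proposition \ref{rough}, and then prove the lemma.

\subsection{Proof of Proposition \ref{rough}}
Put
\[ \psi_n(\theta):=un^2\sin^2(\pi\theta)\,w_n(\theta)a_n(\theta),\qquad P_t^i:=\prod_{i'\ne i}(a_{n_{i'}(t)}w_{n_{i'}(t)})(\xi_{i'}).\]
Then $\psi_0=0$ and $uQ_tA_tW_t=\sum_i\psi_{n_i(t)}(\xi_i)P_t^i$.

\emph{Step 1: discretizing the side lengths.} Let $2^k\le n<2^{k+1}$ and $y:=4^k\theta^2$. By \eqref{s1} and \eqref{s2},
\[ |\psi_n|\lesssim uye^{-4uy}(1+y)^{-1/2},\qquad|\psi_{n+1}-\psi_n|\lesssim2^{-k}uye^{-3uy}.\]
Set $g_k:=(uy)^{1/2}(y\wedge1)^{1/2}e^{-2uy}$. Since $(uy)^{1/2}e^{-uy}\le(y\wedge1)^{1/2}$, we obtain
\[ |\psi_n|\lesssim u^{1/2}g_k,\qquad|\psi_{n+1}-\psi_n|\lesssim2^{-k}g_k.\]

For $0\le l\le k$, let $[n]_l$ be the largest multiple of $2^{k-l}$ not exceeding $n$. Define $\psi_n^0:=\psi_{2^k}$, and $\psi_n^l:=\psi_{[n]_l}-\psi_{[n]_{l-1}}$ for $1\le l\le k$. Set $\psi_n^l:=0$ if $l>k$ or $n=0$. Then $\psi_n=\sum_l\psi_n^l$. For $l\le k$, the function $n\mapsto\psi_n^l$ takes a constant value $\psi_I^l$ on each of the $2^l$ dyadic intervals $I\subset[2^k,2^{k+1})$ of length $2^{k-l}$, and
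\begin{equation}\label{psi}
|\psi_I^l|\lesssim\delta_lg_k,\qquad\delta_l:=\min(u^{1/2},2^{-l}).
\end{equation}
Since $\sum_l2^{l/2}\delta_l\lesssim u^{1/4}$, it suffices to prove, for each fixed $l$, that
\begin{equation}\label{Ul}
\N_2(U_tf)\lesssim2^{l/2}\delta_lL^{3/2}\|f\|_2,\qquad U_t:=\sum_i\psi_{n_i(t)}^l(\xi_i)P_t^i.
\end{equation}

Let $\alpha=(i,I)$ range over the pairs, with $I\subset[2^k,2^{k+1})$ as above and $k\ge l$, for which the time interval $S_\alpha:=\{t:n_i(t)\in I\}$ is non-empty. Let $j=j(\alpha)$ be the time at which $n_i$ reaches $2^k$. Then $j\le\min S_\alpha$, and $j$ determines both $i$ and $k$. So at most $2^l$ indices $\alpha$ share a value of $j$, and their intervals $S_\alpha$ are disjoint. We have
\[ U_t=\sum_\alpha1_{S_\alpha}(t)m_t^\alpha,\qquad m_t^\alpha:=\psi_I^l(\xi_i)P_t^i.\]

\emph{Step 2: symbol estimates.} Put $y_t:=n(t)^2\xi_{i(t)}^2$. Let $q_t:=uy_t$ if $n(t)$ is a power of two, and $q_t:=0$ otherwise. Summing a geometric series in each coordinate gives
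\begin{equation}\label{q}
\sum_{j\le t}q_j\le2\Lambda_t.
\end{equation}
For $t\in S_\alpha$ and $j=j(\alpha)$ we have $n_i(t)^2\xi_i^2\le4y_j$. Hence \eqref{s1}, \eqref{s2} and \eqref{psi} give an absolute constant $c>0$, now fixed, such that
\begin{equation}\label{m}
\begin{aligned}
|m_t^\alpha|^2&\lesssim\delta_l^2q_j(y_j\wedge1)e^{-3c\Lambda_t}&&\text{if }t\in S_\alpha,\\
|m_{t-1}^\alpha-m_t^\alpha|^2&\lesssim\delta_l^2q_j(y_j\wedge1)e^{-3c\Lambda_t}\Big(\frac{y_t\wedge1}{n(t)}\Big)^2&&\text{if }t-1,t\in S_\alpha.
\end{aligned}
\end{equation}
In the second line, the difference vanishes if $i(t)=i$. Otherwise exactly one factor of $P_t^i$ changes, and \eqref{s2} applies to it.

We use the dilation of \S\ref{dil} with the new lazy symbols
\[ h_t:=1-\eps\kappa_{n(t)}\big(1-a_{n(t)}(\xi_{i(t)})\big),\qquad\eps:=c_1/L,\]
where $c_1\le\frac14$ is a small absolute constant. Then $\frac12\le h_t\le1$ and $1-h_t\approx\eps\kappa_{n(t)}(y_t\wedge1)$. By \eqref{budget}, we can choose $c_1$ so that $H_t\ge e^{-c\Lambda_t}$. For $j=j(\alpha)$ we have $\kappa_{n(j)}=1$, and therefore
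\begin{equation}\label{H}
\begin{gathered}
H_t^j\gtrsim\eps(y_j\wedge1)e^{-c\Lambda_t}\quad(t\ge j),\qquad H_{t-1}^j-H_t^j\ge(1-h_t)H_t^j\quad(t>j),\\
\frac{y_t\wedge1}{n(t)}\lesssim\frac{1-h_t}\eps.
\end{gathered}
\end{equation}

\emph{Step 3: the representation.} If $S_\alpha=[t',t'']$ and $j=j(\alpha)$, define a function on $\Z^d\times\Omega$ by
\[ F_\alpha:=\frac{m_{t''}^\alpha}{H_{t''}^j}\,\E_{t''}(\sigma_jf)+\sum_{t'<s\le t''}\frac{m_{s-1}^\alpha-m_s^\alpha}{H_{s-1}^j-H_s^j}\,(\E_{s-1}-\E_s)(\sigma_jf).\]
The quotients act as Fourier multipliers in $x$. They are defined almost everywhere, and are bounded by \eqref{m} and \eqref{H}.

For $t\in S_\alpha$, the operator $\E_t$ annihilates the terms with $s\le t$ and fixes the others. By \eqref{proj} and telescoping, $\Pi(\sigma_j\E_tF_\alpha)=m_t^\alpha f$. Thus
\[ U_tf=\Pi\sum_\alpha1_{S_\alpha}(t)\,\sigma_{j(\alpha)}\,\E_tF_\alpha.\]
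On each atom of $\F_N$, the substitutions $t\mapsto N-t$ and $j\mapsto N+1-j$ put the last sum in the setting of Lemma \ref{future}. Summing over the atoms and using Lemma \ref{N}(2), we get
\[ \N_2(U_tf)^2\lesssim\sum_\alpha\|F_\alpha\|_2^2.\]

\emph{Step 4: the norms of the $F_\alpha$.} The terms of $F_\alpha$ are orthogonal. By \eqref{proj}, $\|\E_t(\sigma_jg)\|_2^2=\langle H_t^jg,g\rangle$ for $g\in L^2(\Z^d)$ and $t\ge j$. Consequently
\[ \|F_\alpha\|_2^2=\int\Big(\frac{|m_{t''}^\alpha|^2}{H_{t''}^j}+\sum_{t'<s\le t''}\frac{|m_{s-1}^\alpha-m_s^\alpha|^2}{H_{s-1}^j-H_s^j}\Big)|\widehat f|^2\,d\xi.\]
By \eqref{m} and \eqref{H}, the sum over $\alpha$ of the expression in parentheses is at most a constant times
\[ \delta_l^2\eps^{-1}2^l\sum_jq_je^{-2c\Lambda_j}+\delta_l^2\eps^{-3}\sum_s(1-h_s)e^{-2c\Lambda_s}\sum_{j\le s}q_j.\]
By \eqref{q}, the first sum is at most $\sum_jq_je^{-c(q_1+\dots+q_j)}\le1/c$. In the second sum,
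\[ e^{-2c\Lambda_s}\sum_{j\le s}q_j\lesssim e^{-c\Lambda_s}\le H_s\le H_{s-1},\]
and $\sum_s(1-h_s)H_{s-1}=1-H_N\le1$. Hence $\sum_\alpha\|F_\alpha\|_2^2\lesssim2^l\delta_l^2L^3\|f\|_2^2$. This proves \eqref{Ul}. \qed

\subsection{Proof of Lemma \ref{future}}
We construct a clock in which $X_t$ satisfies the moment bounds of a Brownian motion.

\emph{Step 1: the clock.} Put $Z_t^\alpha:=\EE(F_\alpha|\G_t)$ and $K_t^\alpha:=1_{S_\alpha}(t)Z_t^\alpha$. We regard $Z_t$ and $K_t$ as vectors indexed by $\alpha$, with Euclidean norm $|\cdot|$. Then
\begin{equation}\label{split}
K_t^\alpha-K_{t-1}^\alpha=1_{S_\alpha}(t)(Z_t^\alpha-Z_{t-1}^\alpha)+\big(1_{S_\alpha}(t)-1_{S_\alpha}(t-1)\big)Z_{t-1}^\alpha.
\end{equation}
Define $\omega_0:=0$ and
\[ \omega_t-\omega_{t-1}:=|Z_t-Z_{t-1}|^2+\sum_\alpha|1_{S_\alpha}(t)-1_{S_\alpha}(t-1)|\,|Z_{t-1}^\alpha|^2.\]
The vector $Z_t-Z_{t-1}$ is $\sigma_t$ times a $\G_{t-1}$-measurable vector, so $\omega_t$ is $\G_{t-1}$-measurable. Each $1_{S_\alpha}$ changes value at most twice, so $\EE\omega_N\le3\sum_\alpha\|F_\alpha\|_2^2$.

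If $\omega_t=\omega_{t-1}$, then $K_t=K_{t-1}$. We may therefore define a continuous path $K(a)$, $a\ge0$, which equals $K_t$ at $a=\omega_t$, is affine between these points, and is constant after $\omega_N$. Set
\[ Y(a):=\sum_\alpha\sigma_{j(\alpha)}K^\alpha(a),\qquad P(a):=\mathbb P(\omega_N>a).\]
Then $X_t=Y(\omega_t)$.

\emph{Step 2: moments.} We claim that for deterministic $0\le a<b$,
\begin{equation}\label{mom}
\EE|Y(b)-Y(a)|^8\lesssim(b-a)^4P(a).
\end{equation}
Let $\eta_t\in[0,1]$ be the proportion of $[\omega_{t-1},\omega_t]$ that lies in $[a,b]$, with $\eta_t:=0$ if $\omega_{t-1}=\omega_t$. Then $\eta_t$ is $\G_{t-1}$-measurable, and
\[ D:=K(b)-K(a)=\sum_t\eta_t(K_t-K_{t-1}),\qquad\sum_t\eta_t^2(\omega_t-\omega_{t-1})\le(b-a)1_{\{\omega_N>a\}}.\]
Split $D$ according to \eqref{split}. The first part is a sum of Hilbert space valued martingale differences, whose squared norms sum to at most $(b-a)1_{\{\omega_N>a\}}$. In the second part, each coordinate has at most two non-zero terms, so its squared norm is at most $2(b-a)1_{\{\omega_N>a\}}$. Burkholder's inequality in Hilbert space gives
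\[ \EE|D|^8\lesssim(b-a)^4P(a).\]

Since $K_t^\alpha=0$ for $t\ge j(\alpha)$, the coordinate $D^\alpha$ involves only the $\eta_t$ with $t\le j(\alpha)$ and the $K_t^\alpha$ with $t<j(\alpha)$. It is therefore $\G_{j(\alpha)-1}$-measurable, and
\[ Y(b)-Y(a)=\sum_j\sigma_j\sum_{\alpha:\,j(\alpha)=j}D^\alpha\]
is again a sum of martingale differences. Each of $K(a)$ and $K(b)$ is a combination of at most two of the $K_t$. By the disjointness hypothesis, at every sample point each inner sum has at most four non-zero terms. So the square function of this martingale is at most $2|D|$. A second use of Burkholder's inequality proves \eqref{mom}.

\emph{Step 3: H\"older continuity.} For an interval $I=[a,b]$, let
\[ \Gamma_I:=|I|^{1/4}\sup_{s,s'\in I,\ s\ne s'}\frac{|Y(s)-Y(s')|}{|s-s'|^{1/4}}.\]
The $4$-variation $\V^4(Y;I)$ of $Y$ on $I$ is at most $\Gamma_I$. Let $\Delta_m$ be the largest absolute increment of $Y$ across one of the $2^m$ equal subintervals of $I$. Kolmogorov's chaining argument gives $\Gamma_I\lesssim\sum_{m\ge0}2^{m/4}\Delta_m$, and \eqref{mom} gives $\|\Delta_m\|_8\lesssim2^{-3m/8}|I|^{1/2}P(a)^{1/8}$. Since $\Gamma_I$ vanishes outside $\{\omega_N>a\}$, H\"older's inequality yields
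\begin{equation}\label{Gam}
\|\Gamma_I\|_q\lesssim|I|^{1/2}P(a)^{1/q},\qquad1\le q\le8.
\end{equation}

\emph{Step 4: oscillation.} For $m\in\Z$, write $\Gamma_m:=\Gamma_{[2^m,2^{m+1}]}$ and $b_m:=2^mP(2^m)$. Then $\max_t|X_t-X_0|\le\sum_m\Gamma_m$. By \eqref{Gam},
\[ \EE\Big(\sum_m\Gamma_m\Big)^2\le2\sum_{m\le m'}\|\Gamma_m\|_4\|\Gamma_{m'}\|_{4/3}\lesssim\sum_{m\le m'}2^{(m-m')/4}b_m^{1/4}b_{m'}^{3/4}\lesssim\sum_mb_m\lesssim\EE\omega_N.\]
The same argument applies on any block $\tau_l\le t\le\tau_{l+1}$, with the clock $\omega_t-\omega_{\tau_l}$. It bounds the mean square of the diameter of $X_t$ on that block by $C\,\EE(\omega_{\tau_{l+1}}-\omega_{\tau_l})$. Summing over $l$ gives $\EE\,\OO_\tau(X_t)^2\lesssim\EE\omega_N$.

\emph{Step 5: jumps.} Let $I_k:=[k\lambda^2,(k+1)\lambda^2]$. A system of $\lambda$-jumps of $X_t$ gives disjoint open intervals $(\omega_{s_l},\omega_{t_l})$. At most $\omega_N/\lambda^2$ of these contain a multiple of $\lambda^2$, and each of the others lies in some $I_k$. Hence
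\[ \lambda^2J_\lambda(X_t)\le\omega_N+\lambda^{-2}\sum_{k\ge0}\V^4(Y;I_k)^4.\]
By \eqref{Gam}, the terms with $k\ge1$ have total expectation $\lesssim\lambda^2\sum_{k\ge1}P(k\lambda^2)\le\EE\omega_N$. For $k=0$ we split $I_0$ dyadically and use $P(a)\le\EE\omega_N/a$:
\[ \|\V^4(Y;I_0)\|_4\lesssim\sum_{m\ge1}(2^{-m}\lambda^2)^{1/2}P(2^{-m}\lambda^2)^{1/4}\lesssim\lambda^{1/2}(\EE\omega_N)^{1/4}.\]
Thus $\lambda^2\EE J_\lambda(X_t)\lesssim\EE\omega_N$. This proves the lemma, and completes the proof of Theorem \ref{main}. \qed

\section{Variation and Pointwise Convergence}

\begin{proof}[Proof of Corollary \ref{cor}]
The maximal and square function inequalities come from $\OO_\tau$, with a single block and with $\tau_l=l$ respectively. For $r>2$, every sequence of measurable functions satisfies
\[ \|\V^r(F_t)\|_{L^{p,\infty}}\le C_{p,r}\sup_\lambda\big\|\lambda J_\lambda(F_t)^{1/2}\big\|_p;\]
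see \cite[\S2]{MSZ1}. Theorem \ref{main} thus gives weak-type bounds for $\V^r(A_tf)$ for all $1<p<\infty$. The Marcinkiewicz theorem turns them into strong-type bounds.

Calder\'on's principle transfers each of these inequalities, with the same constant, to any measure preserving $\Z^d$-action on a $\sigma$-finite space. Given finitely many nested rectangles $\prod_i[-b_i(t),b_i(t)]\subset\R^d$, apply this to the translation action of $\delta\Z^d$ on $\R^d$, with $n_i(t)=\lfloor b_i(t)/\delta\rfloor$. For $f\in C_c(\R^d)$ the resulting averages are Riemann sums, which converge pointwise to the Lebesgue averages as $\delta\to0$. All our functionals are lower semicontinuous. Fatou's lemma, density and monotone convergence give the statement on $\R^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{erg}]
Each finite segment $E_0,\dots,E_N$ is a chain in some $\Z^d$. By transference, the inequalities hold for $(M_tf)_{t\le N}$ with constants independent of $d$, and hence of $N$. Monotone convergence gives them for the whole sequence. In particular, almost everywhere $J_{1/k}(M_tf)<\infty$ for every $k\ge1$, so $M_tf$ is almost everywhere Cauchy. If every $n_i(t)$ tends to infinity, then $(E_t)$ is a F\o lner sequence, and the mean ergodic theorem identifies the limit.
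\end{proof}

\section{Appendix: Limits of the Theorem}

\begin{proof}[Proof of Proposition \ref{sharp}]
By Plancherel's theorem and continuity of the symbols, the squared $L^2$ norm of the square function is $\sup_\xi\sum_t|A_{t+1}(\xi)-A_t(\xi)|^2$.

(1) At $\xi=(1/d,\dots,1/d)$, the symbol of $\{0,\dots,t-1\}^d$ is
\[ (-1)^{t-1}\Big(\frac{\sin(\pi t/d)}{t\sin(\pi/d)}\Big)^d.\]
For $t\le\sqrt d/2$, the second factor is at least $(1-\pi^2/(24d))^d>\frac12$. So the sum is $\gtrsim\sqrt d$ for large $d$.

(2) For $R=1,2,4,\dots$, consider the lattice points in the rectangle and the hexagon
\[ G_R:=\{|m_2|\le1,\ |m_1|\le R\},\qquad G_R':=\{|m_2|\le1,\ |m_1|\le R(2-|m_2|)\}.\]
They are nested, since $G_R\subset G_R'\subset G_{2R}$. Their symbols at $\xi=(0,\frac12)$ are $-1/3$ and $-1/(8R+3)$ respectively, so the sum diverges.

(3) The weak-type $(1,1)$ constants of the centered maximal functions over cubes in $\Z^d$ are unbounded in $d$. This follows from Aldaz's theorem for $\R^d$ \cite{A} and the comparison of discrete and continuous constants in \cite{KMPW}. Choose $d_k$ and $N_k$ so that the constant for the cubes $\{-n,\dots,n\}^{d_k}$, $0\le n\le N_k$, exceeds $k$.

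We build a chain in stages. At stage $k$, first increase by one each $n_i$ already in use. Then run through these cubes in the next $d_k$ unused coordinates, keeping the earlier sides fixed. The resulting chain exhausts $\Z^\infty$.

Let $X$ be the product of countably many copies of the $2$-adic integers, and let $T_i$ add $1$ in the $i$th coordinate. This action is ergodic. Consider functions that depend only on the $k$th block of coordinates modulo a large power of two. They show that the weak-type $(1,1)$ constant of $\sup_t|M_tf|$ is at least $k$, for every $k$. Stein's theorem \cite{S1} states that if the maximal function of a sequence of bounded translation invariant operators on $L^1$ of a compact group is not of weak type $(1,1)$, then it is infinite almost everywhere for some $f\in L^1$. For this $f$, the averages $M_tf$ diverge almost everywhere.
\end{proof}

\end{document}
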